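\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem61}{Theorem 6.1}
\newtheorem*{theorem62}{Theorem 6.2}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}

\begin{document}

\title{Spectral Determination of Real Projective Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every dimension the round real projective space is
determined, among all closed Riemannian manifolds, by the spectrum of its
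Laplacian on functions. (This was known up to dimension six.) More generally,
if a Schr\"odinger operator on a closed connected manifold has the same
spectrum as the Laplacian of a spherical space form with fundamental group of
even order, then the potential vanishes and the manifold has constant
curvature one. In dimensions at least four we also show that the spectrum
rules out a magnetic field.
\end{abstract}

\maketitle

\section{Introduction}

Let
\begin{equation}\label{P}
P=-\Delta+V
\end{equation}
be the Schr\"odinger operator with real potential $V\in C^\infty(M)$ on a
closed connected Riemannian manifold $M$, and let
\begin{equation}\label{eig}
\lambda_0<\lambda_1\le\lambda_2\le\cdots
\end{equation}
be its eigenvalues. One of the oldest problems in spectral geometry is to
decide whether, for $V=0$, these numbers characterize the spaces of constant
positive curvature, beginning with the round $S^n$ and $\RR P^n$. Berger
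\cite{Ber} and Tanno \cite{Ta1} showed that constant positive curvature can be
heard if $n\le6$. Their proofs use the first few heat invariants. In the third
of these the square of the trace-free Ricci tensor carries a factor $6-n$, and
for $n\ge7$ the problem has been open since Tanno's paper of 1973.

In these dimensions the known results restrict the competing manifold in
advance. Tanno \cite{Ta2} characterizes the sphere among metrics close to
constant curvature, and Bettiol, Lauret and Piccione \cite{BLP} treat
homogeneous metrics on the compact rank one symmetric spaces. The results
closest to ours are those of Zelditch \cite{Zel} and of Lin and Schmidt
\cite{LS}. The first says that a metric on a real projective space whose
eigenvalue multiplicities are of maximal growth is round, and the second that
for $n\ge4$ it suffices that all geodesics be closed. Both take the topology
of $M$ as given. This is a real hypothesis, since the fundamental group is not
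a spectral invariant even among spherical space forms \cite{CL}.

We will make no assumption on the topology or the geometry of $M$. By a
spherical space form we mean a quotient $S^n/\Gamma$, $n\ge2$, of the unit
sphere by a finite group $\Gamma\subset O(n+1)$ acting freely. Our main
results are the following.

\begin{theorem61}
If $P$ has the same spectrum as the Laplacian of a spherical space form
$S^n/\Gamma$ with $|\Gamma|$ even, then $V=0$ and $M$ is a spherical space
form $S^n/\Gamma'$ with $|\Gamma'|=|\Gamma|$.
\end{theorem61}

\begin{theorem62}
For every $n\ge2$, a closed Riemannian manifold isospectral to the round
$\RR P^n$ is isometric to it. The same is true of the lens spaces
$L(q;1,\dots,1)$ with $q$ even.
\end{theorem62}

The plan of the proof has a parallel in the work of Guillemin and Wang \cite{GW} on
semi-classical potential wells. They use the first two terms in the expansion
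of the spectral measure, one after the other. The first term is a phase space
area, which is tied to the period of the classical motion. It leaves an
infinite dimensional family of candidates, in the case of the harmonic
oscillator the Zoll potentials. The second term, an integral of $V''$, is then
used to choose among these. For us the two terms are the volume and the total
scalar curvature, and the candidates are the manifolds all of whose geodesics
are closed. By proceeding in this order we avoid the third invariant
altogether when $n\ge4$.

In \S2 we recall the trace formulas we need, and in \S3 we read off from the
spectrum the two integrals above, together with the period and the Maslov
index of the geodesic flow. After one period the flow on the universal cover
of $M$ returns as a deck transformation, $\phi$. The heart of the paper is the
proof that the universal cover is a topological sphere and that $\phi\ne\id$.
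For $n\not\equiv1\pmod 4$ we get this in \S4 from the Maslov index. For
$n\equiv1\pmod4$ the Maslov index does not detect $\phi$, and in \S5 we use
instead the relation between volume and period, and the first singularity of
the wave trace. In \S6 we show that once $\phi\ne\id$ the second invariant is
extremal exactly at the round metric with zero potential. Magnetic fields are
treated in \S7.

Several of the steps are borrowed. The passage from clustered eigenvalues to
periodic geodesics is due to Duistermaat and Guillemin \cite{DG}. It is used
in \cite{Zel}, and Liu and Xu \cite{LX} have recently used the topology of
manifolds with all geodesics closed to prove the spectral rigidity of
$\CC P^n$ among K\"ahler manifolds. We depend on Radeschi and Wilking's proof
of Berger's conjecture for spheres \cite{RW}, and the route from their theorem
and a free involution to constant curvature is that of \cite{LS}. The
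inequality in \S6 is the Berger--Green inequality \cite{Gre}, and the volume
formula is due to Weinstein \cite{Wei} and Yang \cite{Yan}. (The case of it
that we need is proved in an appendix.) Our argument does not settle the
problem when $|\Gamma|$ is odd, and in particular not for $S^n$ itself.

\section{Trace Formulas}

Let $n=\dim M$. If we test the spectral measure of $\hbar^2P$ against the
function $e^{-s}$ we get the heat expansion (see \cite{Gil})
\begin{equation}\label{heat}
(4\pi\hbar^2)^{n/2}\sum_je^{-\hbar^2\lambda_j}\sim
a_0+a_1\hbar^2+a_2\hbar^4+\cdots,
\end{equation}
where
\begin{equation}\label{a01}
a_0=\Vol(M),\qquad a_1=\int_M\Big(\frac{\scal}6-V\Big)
\end{equation}
and
\begin{equation}\label{a2}
a_2=\int_M\frac12\Big(\frac{\scal}6-V\Big)^2
+\frac1{180}\big(|\Rm|^2-|\Ric|^2\big).
\end{equation}

Let $G^t$ be the geodesic flow on the unit tangent bundle, $UM$, which we
identify with the unit cotangent bundle. We assume $n\ge2$, so that $UM$ is
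connected. Conjugate points will always be counted with multiplicity. Let $A$
be a positive self-adjoint classical pseudodifferential operator of order one
on $M$, with principal symbol $|\xi|$ and subprincipal symbol $\sigma$.

\begin{theorem}[\cite{DG}; see also \cite{Col} and {\cite[Ch.~8]{Bes}}]
\label{DGthm}\
\begin{enumerate}
\item[(a)] The operator $e^{-itA}$ is a unitary Fourier integral operator
associated with $G^t$. In particular, by Egorov's theorem, if it differs from
a scalar by a compact operator then $G^t=\id$.
\item[(b)] Suppose $G^T=\id$, $T>0$. Then the number, $\mu$, of times in
$(0,T]$ conjugate to $0$ is the same for all geodesics, and $e^{-iTA}$ is a
pseudodifferential operator of order zero with principal symbol
\begin{equation}\label{symbol}
i^{-\mu}\exp\Big(-i\int_0^T\sigma\circ G^t\,dt\Big).
\end{equation}
\item[(c)] The distribution $\trace e^{-itA}$ is smooth near every $t>0$ which
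is not the length of a closed geodesic.
\end{enumerate}
\end{theorem}

\section{Spectral Invariants for Spherical Space Forms}

Let $S^n/\Gamma$ be a spherical space form with $|\Gamma|$ even. An element of
order two in $\Gamma$ does not have $1$ as an eigenvalue, so $-I\in\Gamma$. If
$n$ is even, every element of $SO(n+1)$ has the eigenvalue $1$, so
$\Gamma=\{\pm I\}$. In any case an element $\gamma\ne\pm I$ has no real
eigenvalue, since neither $\gamma$ nor $-\gamma$ has a fixed point.

The eigenvalues of $S^n/\Gamma$ are the numbers $k(k+n-1)$, the multiplicity
$m_k$ being the dimension of the space of $\Gamma$-invariant spherical
harmonics of degree $k$. By Molien's formula (see \cite{Ik1}),
\begin{equation}\label{molien}
F(z):=\sum_km_kz^k=\frac1{|\Gamma|}\sum_{\gamma\in\Gamma}
\frac{1-z^2}{\det(I-z\gamma)}.
\end{equation}
Since $-I\in\Gamma$, $m_k=0$ for $k$ odd. For $k$ even, the terms
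$\gamma=\pm I$ contribute to $m_k$ a positive amount of order $k^{n-1}$. The
other terms have poles of order at most $(n+1)/2$ and contribute
$O(k^{(n-1)/2})$. Hence
\begin{equation}\label{mk}
m_k>0\quad\text{for all large even }k.
\end{equation}

From now until the end of \S6 we assume that $P$ has this spectrum. By
(\ref{heat}) and (\ref{a01}), $M$ has dimension $n$,
\begin{equation}\label{first}
\Vol(M)=\Vol(S^n)/|\Gamma|,
\end{equation}
and
\begin{equation}\label{second}
\int_M\big(\scal-n(n-1)\big)=6\int_MV\ge0.
\end{equation}
The inequality holds because $\int V=\langle P1,1\rangle$ and $\lambda_0=0$.

Now let $c=(n-1)/2$ and $A=(P+c^2)^{1/2}$. This is an operator of the type
considered in \S2, with $\sigma=0$. Its eigenvalues are the numbers $k+c$ with
multiplicity $m_k$, so
\begin{equation}\label{scalar}
e^{-i\pi A}=i^{-(n-1)}I.
\end{equation}
By Theorem \ref{DGthm}, $G^\pi=\id$ and $i^{-\mu}=i^{-(n-1)}$. Conversely
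suppose $G^T=\id$. The symbol (\ref{symbol}) is constant, so $e^{-iTA}$ is a
scalar plus a compact operator. By (\ref{mk}) the numbers $e^{-iT(k+c)}$ then
converge as $k\to\infty$ through even values, and hence $e^{-2iT}=1$. We have
proved

\begin{proposition}\label{period}
On $UM$, $G^T=\id$ if and only if $T\in\pi\ZZ$. The number of conjugate times
in $(0,\pi]$ satisfies
\begin{equation}\label{maslov}
\mu\equiv n-1\pmod4.
\end{equation}
\end{proposition}

\section{Inverse Spectral Result: Recovering the Universal Cover}

In this section and the next we assume $n\ge4$. We will need two theorems on
manifolds all of whose geodesics are closed.

\begin{theorem}[Bott--Samelson {\cite[7.37]{Bes}}, McCleary \cite{McC}; see
\cite{RW}]\label{BS}
If all geodesics of a closed Riemannian manifold of dimension at least two are
closed, its universal cover is compact and has the integral cohomology ring of
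a sphere, of a complex or quaternionic projective space, or of the Cayley
plane.
\end{theorem}

\begin{theorem}[\cite{RW}]\label{RWthm}
If a Riemannian manifold is homeomorphic to $S^n$, $n\ge4$, and all its
geodesics are closed, then all its prime closed geodesics have the same
length.
\end{theorem}

Let $N$ be the universal cover of $M$ and $\Pi$ the finite group of deck
transformations. By Proposition \ref{period}, for each $v\in UN$ there is a
unique $\phi\in\Pi$ with
\begin{equation}\label{phi}
G^\pi v=d\phi(v).
\end{equation}
It is locally constant in $v$, hence independent of $v$. From
$G^\pi(-G^\pi v)=-v$ we get $\phi^2=\id$, so $G^{2\pi}=\id$ on $UN$.

\begin{lemma}\label{sphere}
$N$ is homeomorphic to $S^n$.
\end{lemma}

\begin{proof}
Suppose first that $\phi=\id$, so that the geodesics of $N$ are
$\pi$-periodic. Along one of them let $Y(t)$ be the matrix, in a parallel
orthonormal frame, of the normal Jacobi fields with $Y(0)=0$ and $Y'(0)=I$.
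Since $dG^\pi=\id$ these fields are periodic. Thus $Y(\pi)=0$, and $Y'(\pi)$
is the matrix of the initial frame with respect to the final one. Its
determinant is $1$ because $N$ is orientable, so $\det Y(t)>0$ for $t$
slightly larger than $\pi$. At a conjugate time $Y'$ maps the kernel of $Y$
isomorphically onto the orthogonal complement of its image, so $\det Y$
vanishes to order exactly the multiplicity. It follows that $\mu$ is even, and
by (\ref{maslov}) that $n$ is odd. The only odd dimensional model in Theorem
\ref{BS} is the sphere.

Suppose next that $\phi\ne\id$, and let $p:UN\to N$ be the projection. The
maps $p\circ G^t$ form a homotopy from $p$ to $\phi\circ p$. By the Gysin
sequence $p^*$ is injective on $H^j(N;\ZZ)$ for $j<n$, so $\phi^*$ is the
identity in these degrees. If the model of $N$ were not the sphere, its
cohomology ring would be generated by a class of even degree less than $n$.
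Then $\phi^*$ would be the identity in all degrees, and the Lefschetz number
of $\phi$ would be $\chi(N)>0$. This is impossible, as $\phi$ has no fixed
point.

In both cases $N$ is a simply connected integral homology sphere, and the
lemma follows from the topological Poincar\'e conjecture (Smale, Freedman).
\end{proof}

By Theorem \ref{RWthm} the prime closed geodesics of $N$ have a common length,
$\ell$. The next lemma is well known, and we include the proof for
completeness.

\begin{lemma}\label{index}
Every geodesic of $N$ has exactly $n-1$ conjugate times in the open interval
$(0,\ell)$.
\end{lemma}

\begin{proof}
Call this number $\iota$. On a prime closed geodesic the index form on normal
fields vanishing at both ends has index $\iota$ and nullity $n-1$. These
fields have codimension $n-1$ among the periodic normal fields, on which the
nullity is $2(n-1)$. In passing to the larger space the index cannot decrease,
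and the sum of index and nullity increases by at most $n-1$. Hence the index
of the closed geodesic is $\iota$ as well. In the same way the index of its
$r$-th iterate is $r\iota+(r-1)(n-1)$, which exceeds $\iota+1$ if $r\ge2$.

The energy on the free loop space $\Lambda$ of $N$ is a Morse--Bott function
whose critical manifolds are $N$ and one copy of $UN$ for each $r\ge1$. In
particular $\iota$ is the same for all geodesics, and the first non-zero group
$H_j(\Lambda,N;\ZZ_2)$ occurs for $j=\iota$. On the other hand the evaluation
map $\Lambda\to N$ is a fibration with a section, so
$\pi_j(\Lambda,N)=\pi_{j+1}(N)$. By the relative Hurewicz theorem the first
non-zero group occurs for $j=n-1$.
\end{proof}

Since $G^\ell=\id$ on $UM$ and $G^{2\pi}=\id$ on $UN$, Proposition
\ref{period} leaves only the possibilities $\ell=\pi$ and $\ell=2\pi$. The
first occurs exactly when $\phi=\id$. In that case $\mu=2(n-1)$ by Lemma
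\ref{index}, and (\ref{maslov}) gives $n\equiv1\pmod4$. To summarize:

\begin{proposition}\label{alternative}
$N$ is a topological sphere whose prime closed geodesics all have length
$\ell$, and either
\begin{enumerate}
\item[(i)] $\phi\ne\id$ and $\ell=2\pi$, or
\item[(ii)] $\phi=\id$, $\ell=\pi$ and $n\equiv1\pmod4$.
\end{enumerate}
\end{proposition}

\section{Inverse Spectral Result: Recovering the Antipodal Map}

We now use the first invariant, (\ref{first}), to exclude case (ii). So assume
that (ii) holds; in particular $n\ge5$. The counterpart of the area--period
relation of \cite{GW} is the Weinstein--Yang formula, of which we only need
the inequality
\begin{equation}\label{WY}
\Vol(N)\le\Big(\frac\ell{2\pi}\Big)^n\Vol(S^n)
\end{equation}
(see Appendix A). Since $\Vol(N)=|\Pi|\Vol(M)$ and $\ell=\pi$, this gives
\begin{equation}\label{big}
|\Gamma|\ge2^n|\Pi|.
\end{equation}
For $\RR P^n$ this is already a contradiction. In general we will show that a
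group as large as this forces $M$ to have a closed geodesic which is too
short. Let $d$ be the largest order of an element of $\Gamma$.

\begin{lemma}\label{group}
$d\ge|\Gamma|/(n+1)$.
\end{lemma}

\begin{proof}
We use the following facts from \cite[\S\S5.3--5.4]{Wol}. The abelian
subgroups of $\Gamma$ are cyclic, and its Sylow subgroups are cyclic or
generalized quaternion. A finite group whose Sylow subgroups are all cyclic
has a cyclic normal subgroup with cyclic quotient.

A quaternion subgroup of order eight, whose central involution must be $-I$,
would make $\RR^{n+1}$ a vector space over the quaternions. This is impossible
since $n+1\equiv2\pmod4$. So $\Gamma$ has a cyclic normal subgroup $C_0$ with
$\Gamma/C_0$ cyclic. Let $C$ be the centralizer of $C_0$. It is normal, and it
is abelian because $C_0$ is central in it with cyclic quotient. Hence $C$ is
cyclic and is its own centralizer. Therefore $\Gamma/C$ acts faithfully on
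$C$, and so acts freely on the set of faithful characters of $C$. The
characters of $C$ which occur in $\CC^{n+1}$ are faithful, because $C$ acts
freely on $S^n$, and they are permuted by $\Gamma$. Thus $|\Gamma/C|\le n+1$.
\end{proof}

Since $2^{n-1}>n+1$ for $n\ge5$, Lemma \ref{group} and (\ref{big}) give
\begin{equation}\label{d}
d>2|\Pi|\ge2.
\end{equation}

\begin{lemma}\label{short}
$M$ has a closed geodesic of length $2\pi/d$.
\end{lemma}

\begin{proof}
Write the eigenvalues of $\gamma\in\Gamma$ as $e^{\pm i\theta_a(\gamma)}$,
with $0\le\theta_a\le\pi$ and $1\le a\le(n+1)/2$. For $\gamma\ne I$ they are
roots of unity, different from $1$, of order at most $d$, so
$\theta_a(\gamma)\ge2\pi/d$. The eigenvalues of an element of order $d$ are
primitive $d$-th roots of unity, so equality occurs for a suitable power of
such an element.

The trace of $e^{-itA}$ is the boundary value, from $\operatorname{Im}t<0$, of
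$e^{-ict}F(e^{-it})$. By (\ref{molien}) it is given on the interval
$0<t<2\pi/d$ by
\[
\trace e^{-itA}=\frac{2i\sin t}{|\Gamma|}\sum_{\gamma\in\Gamma}\ \prod_a
\frac1{2\cos t-2\cos\theta_a(\gamma)}.
\]
As $t$ increases to $2\pi/d$ the term $\gamma=I$ stays bounded. All other
terms of the sum are positive, and at least one tends to infinity. By
(\ref{d}), $\sin(2\pi/d)\ne0$. Hence the trace is singular at $2\pi/d$, and
the lemma follows from Theorem \ref{DGthm}(c).
\end{proof}

The $|\Pi|$-th iterate of this geodesic is contractible. It therefore lifts to
a closed geodesic in $N$ of length $2\pi|\Pi|/d$, which by (\ref{d}) is less
than $\pi=\ell$. This contradiction disposes of case (ii).

We are thus in case (i). By (\ref{phi}) all geodesics issuing from a point
$x\in N$ meet at $\phi(x)$ at time $\pi$, so $\pi$ is a conjugate time of
multiplicity $n-1$. By Lemma \ref{index} there is no other in $(0,2\pi)$. This
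proves

\begin{proposition}\label{antipodal}
The involution $\phi$ has no fixed points, $\exp_x(\pi v)=\phi(x)$ for every
unit vector $v$ at $x\in N$, and no geodesic has a conjugate time in
$(0,\pi)$.
\end{proposition}

\section{Inverse Spectral Result: Recovering the Metric and the Potential}

We now bring in the second invariant, (\ref{second}), using the argument of
\cite{Gre}. Assume first that $n\ge4$. For $v\in UM$ let
$\gamma_v:[0,\pi]\to M$ be the geodesic with initial velocity $v$. By
Proposition \ref{antipodal} its index form, $\mathcal I$, is non-negative on
normal fields vanishing at both ends. If $E$ is a parallel unit normal field
and $K$ denotes sectional curvature, then
\begin{equation}\label{I}
0\le\mathcal I(\sin t\,E,\sin t\,E)
=\int_0^\pi\sin^2t\,\big(1-K(\dot\gamma_v,E)\big)\,dt.
\end{equation}
Sum over an orthonormal frame of such fields and integrate over $UM$. Since
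the Liouville measure is invariant under $G^t$, the result is
\[
\frac\pi2\int_{UM}\big(n-1-\Ric(v,v)\big)\,dv
=\frac{\pi\Vol(S^{n-1})}{2n}\int_M\big(n(n-1)-\scal\big).
\]
This is non-negative by (\ref{I}) and non-positive by (\ref{second}), so it is
zero. It follows, first, that $\langle P1,1\rangle=\int V=0$. As $P\ge0$, this
means that $V=P1=0$. It follows, second, that equality holds in (\ref{I}) for
all $v$ and $E$. A null vector of a non-negative form lies in its kernel, so
$\sin t\,E$ is a Jacobi field. Hence $K\equiv1$.

For $n=2$ and $n=3$ one can argue as in \cite{Ber}. By the Cauchy--Schwarz
inequality the first term of (\ref{a2}) is at least its value for
$S^n/\Gamma$, with equality only if $\scal-6V\equiv n(n-1)$. If $n=2$, then
$|\Rm|^2-|\Ric|^2=\scal^2/2$ and the mean of $\scal$ is at least $2$ by
(\ref{second}). So equality of the invariants $a_2$ forces $\scal\equiv2$ and
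$V=0$. If $n=3$, then $|\Rm|^2-|\Ric|^2$ is three times the square of the
trace-free Ricci tensor. So $M$ has constant curvature and $V$ is constant,
whence $V=\lambda_0=0$ and $\scal\equiv6$.

Thus in all dimensions $M$ is a spherical space form, and (\ref{first}) gives
the order of its fundamental group. We have arrived at

\begin{theorem}\label{main}
If $P$ has the same spectrum as the Laplacian of a spherical space form
$S^n/\Gamma$ with $|\Gamma|$ even, then $V=0$ and $M$ is a spherical space
form $S^n/\Gamma'$ with $|\Gamma'|=|\Gamma|$.
\end{theorem}

When $V=0$ from the outset, $M$ need not be assumed connected, since this
follows from $m_0=1$. If $\Gamma=\{\pm I\}$, then $\Gamma'$ has order two and
so equals $\{\pm I\}$. Next let $n$ be odd, let $q\ge4$ be even, and let
$\Gamma$ be generated by multiplication by $\zeta=e^{2\pi i/q}$ on
$\CC^{(n+1)/2}$, so that $S^n/\Gamma=L(q;1,\dots,1)$. The only terms of
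(\ref{molien}) with a pole at $\zeta$ are the two equal terms
$\gamma=\zeta^{\pm1}$, so $F$ has a pole of order $(n+1)/2$ there. Hence some
element of $\Gamma'$ has the eigenvalues $\zeta^{\pm1}$, each with
multiplicity $(n+1)/2$. This element is conjugate in $O(n+1)$ to the generator
of $\Gamma$, and it generates $\Gamma'$ because $|\Gamma'|=q$. This gives

\begin{theorem}\label{RP}
For every $n\ge2$, a closed Riemannian manifold isospectral to the round
$\RR P^n$ is isometric to it. The same is true of the lens spaces
$L(q;1,\dots,1)$ with $q$ even.
\end{theorem}

\begin{remark}
In Theorem \ref{main} one cannot conclude that $M$ is isometric to
$S^n/\Gamma$. Ikeda \cite{Ik2} found isospectral non-isometric lens spaces
with groups of odd order. Adjoining $-I$ to both groups replaces $F$ by its
even part, so the new quotients are again isospectral. They are not isometric,
since each of the original groups is the set of elements of odd order in the
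enlarged one.
\end{remark}

\begin{remark}
If $|\Gamma|$ is odd, the period in Proposition \ref{period} becomes $2\pi$,
and nothing above forces the geodesics from a point to refocus at time $\pi$.
On non-round Zoll spheres they do not, and the inequality (\ref{I}) is then
not available.
\end{remark}

\section{An Inverse Result for Schr\"odinger Operators with Magnetic Fields}

Let $\alpha$ be a real one-form on $M$, with magnetic field $B=d\alpha$, and
let
\begin{equation}\label{mag}
P_\alpha=(d+i\alpha)^*(d+i\alpha)+V.
\end{equation}
Suppose that $P_\alpha$ has the spectrum of $S^n/\Gamma$, with $|\Gamma|$ even
and $n\ge4$. Weyl's law gives $\dim M=n$ and (\ref{first}). The operator
$A=(P_\alpha+c^2)^{1/2}$ satisfies (\ref{scalar}), so $G^\pi=\id$, but now
$\sigma(v)=\alpha(v)$. By (\ref{symbol}) the continuous function
$v\mapsto\int_{\gamma_v}\alpha$ is constant modulo $2\pi$, and hence constant.
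It changes sign when the geodesic is reversed, so
\begin{equation}\label{flux}
\int_{\gamma_v}\alpha=0\qquad\text{for all }v\in UM.
\end{equation}
Any $T$ with $G^T=\id$ is commensurable with $\pi$, so the integral in
(\ref{symbol}) vanishes for all such $T$. Therefore Proposition \ref{period}
holds as before. So do the results of \S4 and \S5, which did not use
(\ref{second}).

The inequality in (\ref{second}) is no longer evident, and we replace \S6 by
the theorem of Berger, Kazdan, Weinstein and Yang
(\cite[Appendices D and E]{Bes}, \cite{Yan}): \emph{a closed Riemannian
manifold in which the cut locus of every point is a single point at distance
$\pi$ is the unit sphere.} To see that it applies to $N$, let $D$ be the closed
ball of radius $\pi$ in $T_xN$. By Proposition \ref{antipodal}, $\exp_x$
induces a map from $D/\partial D\cong S^n$ to $N$ which is a local
diffeomorphism on the interior of $D$. It is a local homeomorphism at the
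remaining point too, since by (\ref{phi})
\[
\exp_x\big((\pi-s)v\big)=\exp_{\phi(x)}\big(-s\,d\phi(v)\big).
\]
So it is a covering map, and thus a homeomorphism. The cut locus of $x$ is
therefore the point $\phi(x)$, at distance $\pi$. Hence $N$ is the unit sphere
and $\phi=-I$.

Now lift $\alpha$ to $N$. On a great two-sphere write $B$ as a function, $b$,
times the area form. Since $\phi$ preserves $B$ and reverses the orientation
of this two-sphere, $b$ is odd. By (\ref{flux}) and Stokes' theorem the
integral of $b$ over every hemisphere is zero, and an odd function with this
property vanishes (Funk; see \cite[\S3.4]{Gro}). Thus $B=0$. As $\pi_1(M)$ is
finite, $\alpha$ is exact, and $P_\alpha$ is unitarily equivalent to the
operator (\ref{P}). From Theorem \ref{main} we obtain

\begin{theorem}
Let $n\ge4$. If the operator (\ref{mag}) has the same spectrum as the
Laplacian of a spherical space form $S^n/\Gamma$ with $|\Gamma|$ even, then
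$\alpha$ is exact, $V=0$, and $M$ has constant curvature one.
\end{theorem}

\begin{remark}
This argument also shows that, for $n\ge4$, $\RR P^n$ is determined by the
asymptotics of its spectrum. Suppose only that the Laplace eigenvalues of a
closed connected manifold $M$ satisfy
\[
\sqrt{\lambda_j(M)}-\sqrt{\lambda_j(\RR P^n)}\to0.
\]
Then Weyl's law gives the dimension and (\ref{first}), and (\ref{scalar})
holds modulo a compact operator, which is enough for Proposition \ref{period}.
Case (ii) of Proposition \ref{alternative} is excluded by (\ref{big}) alone.
So $N$ is the unit sphere as above, and $|\Pi|=2$ by (\ref{first}).
\end{remark}

\appendix
\section{The Volume--Period Relation}

We prove (\ref{WY}), following the method of \cite{Wei} and \cite{Yan}. Let
$N$ be homeomorphic to $S^n$, where $n=2r+1$ with $r\ge2$ even, and suppose
that all its geodesics are closed with least period $\ell$. The geodesic flow
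makes $UN$ a principal circle bundle over a closed manifold $Q$ of dimension
$4r$. Let $e\in H^2(Q;\ZZ)$ be its Euler class and let $\vartheta$ be the
contact form on $UN$. Then $\vartheta/\ell$ is a connection form, and its
curvature is a symplectic form on $Q$ representing $\pm e$. Hence
\[
(n-1)!\,\Vol(S^{n-1})\Vol(N)
=\Big|\int_{UN}\vartheta\wedge(d\vartheta)^{n-1}\Big|
=\ell^n\,\big|\langle e^{2r},[Q]\rangle\big|.
\]
Since $(n-1)!\,\Vol(S^{n-1})\Vol(S^n)=2(2\pi)^n$, we have to show that
\begin{equation}\label{two}
\big|\langle e^{2r},[Q]\rangle\big|\le2.
\end{equation}

The Euler class of $N$ is zero, so $H^j(UN;\ZZ)=0$ for $0<j<2r$, and
$H^{2r}(UN;\ZZ)\cong\ZZ$ by restriction to a fiber $S^{2r}$. By the Gysin
sequence of the circle bundle, the cohomology of $Q$ in degrees less than $2r$
is freely generated, as a group, by powers of $e$, and there is an exact
sequence
\begin{equation}\label{gysin}
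0\longrightarrow\ZZ\,e^r\longrightarrow H^{2r}(Q;\ZZ)\longrightarrow
H^{2r}(UN;\ZZ)\longrightarrow0.
\end{equation}
So $x=e^r$ is a primitive vector in a lattice of rank two. The intersection
form on this lattice is unimodular, so there is a $y\in H^{2r}(Q;\ZZ)$ with
$x\cdot y=1$.

The map $\rho(v)=-v$ conjugates the circle action to its inverse. It therefore
descends to $Q$, and $\rho^*e=-e$. Since $r$ is even, $\rho^*$ fixes $x$. It
also fixes the non-zero class $x^2$, and so preserves the intersection form.
On $H^{2r}(UN;\ZZ)$ it acts by $-1$, the degree of the antipodal map of
$S^{2r}$. By (\ref{gysin}), $y+\rho^*y=ax$ for some integer $a$, and hence
\[
2=x\cdot(y+\rho^*y)=a\,(x\cdot x).
\]
This proves (\ref{two}).

\end{document}
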